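\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Discontinuous phase transition for percolation on a randomly stretched square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stretch the square lattice in both directions, so that the gaps between consecutive columns and between consecutive rows are i.i.d.\ copies of a positive random variable $\xi$. Open each edge $e$ with probability $p^{|e|}$, where $|e|$ is its length.
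We show that percolation is governed by the moment $\E(p^{-\xi})$. There is an infinite cluster when this moment is close enough to one. If $\xi$ is bounded away from zero, there is none when it is infinite.
We determine $\log(1/p_c)$ up to universal constants for every law of $\xi$.
For a class of laws that includes the passage times of a Brownian motion with small drift, we compute $p_c$ exactly and prove that there is an infinite cluster at $p_c$.
We also obtain subgraphs of $\Z^2$, with an arbitrarily small density of deleted lines, on which the Ising model has an explicit critical temperature and a discontinuous magnetization.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns bond percolation on a square lattice whose columns and rows are both placed at random. We identify the moment of the spacings that controls percolation, and we deduce that the phase transition can be discontinuous.

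\subsection{Setting and main results}

Let $\xi$ be a positive random variable. Let $\Lambda$ and $\Lambda'$ be independent two-sided renewal processes that contain $0$ and have gaps distributed as $\xi$. The \emph{stretched lattice} is the rectangular grid with vertex set $\Lambda\times\Lambda'$. Given the \emph{environment} $(\Lambda,\Lambda')$ and $p\in(0,1]$, edges are open independently, an edge $e$ of length $|e|$ being open with probability $p^{|e|}$. We write $\PP_p$ for the joint law of the environment and the edges, $o$ for the origin, and
\[
\theta(p):=\PP_p(o\leftrightarrow\infty),\qquad p_c:=\inf\{p;\ \theta(p)>0\}.
\]
If $\theta(p)>0$, then the origin percolates with positive probability in almost every environment; see Section~\ref{s:equiv}.

Hil\'ario, S\'a, Sanchis and Teixeira \cite{HSST1} related the existence of a phase transition to the moments of $\xi$ when one direction is stretched. They raised the problem of stretching both directions with a general law. Our first two results give moment conditions for this model at each fixed value of $p$.

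\begin{theo}\label{t:perc}
For every $p_0\in(1/2,1)$ there exist $\varepsilon(p_0)>0$ and $\theta_0(p_0)>0$ such that, for every law of $\xi$ and every $p$, the condition
\begin{equation}\label{e:hyp}
\E\big(p^{-\xi}\,\one_{\{p^\xi<p_0\}}\big)\le\varepsilon(p_0)
\end{equation}
implies $\theta(p)\ge\theta_0(p_0)$. In particular, there is a universal $\varepsilon_*\in(0,1]$ such that $\E(p^{-\xi})\le1+\varepsilon_*$ implies $\theta(p)\ge\theta_0(3/4)$.
\end{theo}

\begin{theo}\label{t:noperc}
There is a universal $K>1$ such that $\theta(p)=0$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $\PP(p^\xi\le t)\ge Kt$ for some $t\in(0,1)$;
\item $\xi$ is bounded away from zero and $\E(p^{-\xi})=\infty$.
\end{enumerate}
In case (a) there is almost surely an infinite dual cluster.
\end{theo}

By (b), the integrability required in \eqref{e:hyp} cannot be weakened. This is what allows us to work at the critical point itself. Define
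\[
p_*:=\inf\{p\in(0,1];\ \E(p^{-\xi})<\infty\}.
\]

\begin{theo}\label{t:jump}
Suppose that $p_*\in(0,1)$ and that \eqref{e:hyp} holds at $p=p_*$ for some $p_0\in(1/2,1)$. This is the case if $\E(p_*^{-\xi})\le 1+\varepsilon_*$. Then
\[
p_c=p_*\qquad\text{and}\qquad\theta(p_c)>0 .
\]
Moreover, for every $p<p_c$ there is almost surely an infinite dual cluster.
\end{theo}

Here are two examples.

\emph{Brownian passage times.} Let $\xi$ be the time at which a Brownian motion with drift $b>0$ first reaches $1$. Then $\E(e^{\lambda\xi})=\exp(b-\sqrt{b^2-2\lambda})$ for $\lambda\le b^2/2$, and this expectation is infinite for larger $\lambda$. Hence, whenever $e^b\le1+\varepsilon_*$,
\[
p_c=e^{-b^2/2}\qquad\text{and}\qquad\theta(p_c)>0 .
\]

\emph{Rare long gaps in $\Z^2$.} Fix $\rho\in(1/2,1)$ and $\alpha>1$. Let $\PP(\xi=k)=\gamma\rho^kk^{-\alpha}$ for $k\ge2$, and put the remaining mass at $1$. The model is then ordinary Bernoulli percolation on the subgraph $\cG$ of $\Z^2$ formed by the vertical lines through $\Lambda$ and the horizontal lines through $\Lambda'$. Taking $p_0=\rho$, we find that $p_c=\rho$ and $\theta(p_c)>0$ for all small $\gamma>0$. If instead $\alpha\le1$, then $\theta(\rho)=0$ by Theorem~\ref{t:noperc}.

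The jump carries over to dependent models.

\begin{coro}\label{c:ising}
Let $\xi$ be integer-valued and as in Theorem~\ref{t:jump}, and let $q\ge1$. For almost every $\cG$, the free and the wired random-cluster measures on $\cG$ with parameters $(p,q)$ have an infinite cluster if and only if
\[
\frac{p}{p+q(1-p)}\ge p_* .
\]
In particular, the Ising model on $\cG$ with unit couplings has positive spontaneous magnetization if and only if $\tanh\beta\ge p_*$.
\end{coro}

For an arbitrary law we can locate the critical point up to constants. Let $\|\xi\|:=\inf\{r>0;\ \E(e^{\xi/r})\le2\}\in(0,\infty]$.

\begin{coro}\label{c:orlicz}
There is a universal $C_0$ such that, for every positive random variable $\xi$,
\[
\frac{1}{C_0\|\xi\|}\le\log\frac1{p_c}\le\frac{C_0}{\|\xi\|}.
\]
\end{coro}

The jump in Theorem~\ref{t:jump} comes with diverging lengths. Let $B_n$ be the set of vertices that lie at most $n$ columns and at most $n$ rows away from $o$.

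\begin{prop}\label{p:lengths}
Let $\xi$ be as in Theorem~\ref{t:jump}. There is $c_1>0$, depending on the law of $\xi$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For all $n\ge2$, $\ \PP_{p_c}(o\leftrightarrow\partial B_n,\ o\not\leftrightarrow\infty)\ge c_1\min\{1,n\PP(p_c^\xi\le1/n)\}^4$.
\item If $\E(p_*^{-\xi})\le1+\varepsilon_*/2$, then $\PP_p(o\leftrightarrow\partial B_n)\ge c_1$ for all $p<p_c$ close enough to $p_c$ and all $n\le\exp(c_1/(p_c-p))$.
\end{enumerate}
\end{prop}

In the Brownian example the bound in (a) is of order $(\log n)^{-6}$.

Theorem~\ref{t:jump} requires $\E(p_*^{-\xi})$ to be finite, so it does not cover geometric or exponential gaps. For those laws we do not determine the order of the transition. Nor do we treat dimensions three and higher.

\subsection{Related work and motivation}

Disorder that is constant along lines goes back to the layered Ising model of McCoy and Wu \cite{MW}. The basic questions are whether the phase transition survives such disorder, where it is located, and whether its nature changes. For lattices stretched in one direction, the first question was studied in \cite{HSST1}, following work on the contact process \cite{BDS}. The sufficient condition of \cite{HSST1} was weakened in \cite{GLSS}.

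Lattices stretched in every direction were introduced by Jonasson, Mossel and Peres \cite{JMP}. They proved that there is a phase transition in $\Z^3$ with exponential gaps, and conjectured a planar analogue. Hoffman \cite{Hof} proved the conjecture for geometric gaps. A second proof, with explicit constants, is given in \cite{HSST2}. That paper also rules out percolation when the gaps are unbounded in one direction and have no exponential moment in the other. Thus the qualitative part of Corollary~\ref{c:orlicz}, that $p_c<1$ exactly when $\xi$ has an exponential moment, is essentially contained in \cite{Hof,HSST2}.

These proofs require the probability of a long gap to be a large power of the probability of crossing it. They therefore do not reach the critical point. Theorem~\ref{t:perc} works with the first power and with no logarithmic correction. To our knowledge, neither the value of $p_c$ nor the order of the transition was previously known for any nondegenerate law in this model.

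On $\Z^2$ there is no infinite cluster at criticality \cite{Gri99}, and the same has been announced for all quasi-transitive graphs with $p_c<1$ \cite{OAI}. Jumps are known for inverse-square percolation on the line \cite{AN}, for logarithmic wedges \cite{CC}, and for a unimodular random graph constructed by Angel and Hutchcroft \cite{AH}. A recent paper \cite{BSSS} finds a jump in a two-parameter model. There, a background at the homogeneous critical value is made to percolate by a sparse set of supercritical sites. In Theorem~\ref{t:jump} there is one parameter, the background is supercritical, and rare weak lines cause the transition. A similar role for weak links has been proposed in physics for the scratched XY model \cite{PYP}.

Our proof borrows two ideas. Cutting the environment into blocks of random length that end in good stretches, and estimating recursively the conditional probability of crossing a block, is the approach of Basu and Sly \cite{BS} to embeddings of random sequences; see also \cite{Gacs,Hof}. The way in which we combine two nearby obstacles imitates the decimation rule of strong-disorder renormalization \cite{Fisher}. The new ingredient is a cost whose mean per unit length is carried from one scale to the next with only summable losses.

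\subsection{Equivalent formulations}\label{s:equiv}

Let $U$ be a random variable with values in $(0,1]$, and let $(u_i)_{i\in\Z}$, $(v_j)_{j\in\Z}$ be independent copies of $U$. Given these, open the edges of $\Z^2$ independently, with probability
\begin{equation}\label{e:model}
u_i\ \text{ for }\{(i-1,j),(i,j)\},\qquad v_j\ \text{ for }\{(i,j-1),(i,j)\}.
\end{equation}
The stretched lattice is the case $U=p^\xi$, and every law of $U$ with $U<1$ is of this form. We prove Theorems~\ref{t:perc} and~\ref{t:noperc} for a general $U$, and write $\PP$ for the joint law.

The configuration is a monotone function of the $u_i$, the $v_j$ and independent uniform labels on the edges. The Harris--FKG inequality therefore holds under $\PP$, and also conditionally on $(u_i)$. The law $\PP$ is invariant under exchanging the coordinates, and it is ergodic under translation by $(1,1)$. So an infinite cluster exists with probability zero or one. In the latter case, since all edge probabilities are positive, the origin percolates with positive probability in almost every environment.

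For integer-valued $\xi$, an edge of the stretched lattice corresponds to a path of $\cG$ between consecutive points of $\Lambda\times\Lambda'$. We call such a path a \emph{side}. The edge is open when all the unit edges of the side are open.

\subsection{Overview of the paper}

A column with parameter $u$ has an open horizontal edge about once in every $1/u$ rows. The condition $\E(1/U)<\infty$ says that the expected number of scales $2^j$ at which one of the first $2^j$ columns has $1/u>2^j$ is finite. There is no power of the scale to spare, so a renormalization that loses a constant factor at each step cannot prove Theorem~\ref{t:perc}.

Section~\ref{s:prelim} collects inequalities for crossings and for stopped sequences. In Section~\ref{s:env} we cut the columns into i.i.d.\ words at every scale. We give each word a cost, which measures the height needed to cross it. In Section~\ref{s:cross} we show that the mean cost per unit length decreases at each step by an amount comparable to the probability of failing to cross, up to second-order errors. The failure probabilities are therefore summable over the scales. Section~\ref{s:proofs} derives the results stated above.

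\section{Crossings and stopped sequences}\label{s:prelim}

A \emph{word} is a finite sequence $W=(u_1,\dots,u_n)$ of numbers in $(0,1]$, called letters. Its length is $|W|=n$, and concatenation is written as a product. A \emph{subword} consists of consecutive letters.

Consider the rectangle $\{0,\dots,n\}\times\{0,\dots,H-1\}$, with the horizontal probabilities in \eqref{e:model} given by $W$ and with the $v_j$ random. Let $\pi(W,H)$ be the probability that it has an open left-right crossing, and $\nu(W,H)$ the probability that it has an open top-bottom crossing. Both probabilities are averaged over the $v_j$.

We will use the function
\[
\psi(z):=\frac{2z^2}{2z+1}=z-\frac z{2z+1},\qquad z\ge0 .
\]
It is increasing and convex, and it satisfies
\begin{equation}\label{e:psi}
z-\tfrac12\le\psi(z)\le z-\tfrac13\min\{z,1\},\qquad \psi'(z)\le\min\{1,4z\}.
\end{equation}

\begin{lemma}\label{l:basic}
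The following hold for all words and all integers $H,m\ge1$.
\begin{enumerate}[label=(\roman*)]
\item $\pi(W,H)$ is nondecreasing in $H$. If $V$ is a subword of $W$, then $\pi(V,H)\ge\pi(W,H)$ and $\nu(V,H)\le\nu(W,H)$.
\item $\pi(VEW,H)\ge\pi(VE,H)\,\nu(E,H)\,\pi(EW,H)$.
\item $\nu(W,mH)\ge\big(\nu(W,2H)\,\pi(W,H)\big)^m$.
\item $1-\pi(W,2H)\le(1-\pi(W,H))^2$. Equivalently,
\[
2\Big(\frac1{\pi(W,2H)}-1\Big)\le\psi\Big(\frac1{\pi(W,H)}-1\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is an inclusion of events. For (ii), a vertical crossing above $E$ meets every horizontal crossing above $VE$ and every horizontal crossing above $EW$; now apply FKG. For (iii), cut the rectangle into $m$ bands of height $H$. Cross each pair of consecutive bands vertically and each inner band horizontally, and apply FKG. For (iv), the two halves of the rectangle involve different edges and different $v_j$, so they are crossed independently.
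\end{proof}

Let $A(n,H)$ be the $\PP$-probability that a rectangle of $n\times H$ vertices has no left-right crossing. By symmetry, it is also the probability that a rectangle of $H\times n$ vertices has no top-bottom crossing. Set
\[
w_j:=A(2^{j+1},2^j).
\]
A rectangle of $4H\times H$ vertices is crossed if three overlapping $2H\times H$ rectangles are crossed horizontally and their two overlaps are crossed vertically. Hence
\begin{equation}\label{e:five}
w_{j+1}\le A(2^{j+2},2^j)\le5w_j .
\end{equation}

We now turn to stopped sequences. Let $W_1,W_2,\dots$ be i.i.d.\ random words, arranged in consecutive \emph{groups} of $M$ words. Suppose that each group is declared good or not by a fixed rule depending only on that group, and that it is good with probability at least $3/4$. Let $T$ be the index of the first good group, and let $N:=MT$.

\begin{lemma}\label{l:stop}
We have $\E(|W_1\cdots W_N|^2)\le4\,\E(|W_1\cdots W_M|^2)$. Moreover, let $B:=160M$, and let $f,g$ be nonnegative functions of a word with $B\,\E g(W_1)\le1/2$. Then
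\begin{align}
\E\Big[2^T\sum_{i\le N}f(W_i)\Big]&\le B\,\E f(W_1),\label{e:tag1}\\
\E\Big[2^T\sum_{i\le N}f(W_i)\Big(\prod_{l\le N,\ l\ne i}\big(1+g(W_l)\big)-1\Big)\Big]&\le6B^2\,\E f(W_1)\,\E g(W_1).\label{e:tag2}
\end{align}
\end{lemma}

\begin{proof}
The $t$-th group is independent of the event $\{T\ge t\}$, which has probability at most $4^{-(t-1)}$. The first claim follows from Minkowski's inequality.

Let $r\ge1$ and let $g_1,\dots,g_r$ be nonnegative. Fix $t$ and indices $i_1<\dots<i_r\le Mt$. On $\{T=t\}$ the first $t-1$ groups are not good, and at least $t-1-r$ of them contain none of these indices. By independence,
\[
\E\Big[2^T\sum_{i_1<\dots<i_r\le N}\ \prod_{h=1}^r g_h(W_{i_h})\Big]\le\sum_{t\ge1}2^t\,\frac{(Mt)^r}{r!}\,4^{-(t-1-r)}\prod_{h=1}^r\E g_h(W_1).
\]
Since $t^r/r!\le2^re^{t/2}$, the sum over $t$ is at most $20(8M)^r\le B^r$. The case $r=1$ is \eqref{e:tag1}. Expanding the product in \eqref{e:tag2}, we bound its left-hand side by $\sum_{r\ge1}(r+1)B^{r+1}\,\E f\,(\E g)^r\le6B^2\,\E f\,\E g$.
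\end{proof}

\section{The multiscale scheme}\label{s:multi}

The goal of this section is the following estimate.

\begin{prop}\label{p:main}
There is a universal $\delta\in(0,1/2)$ with the following property. For every $p_0\in(1/2,1)$ there exist $j_0$ and $\varepsilon>0$ such that
\begin{equation}\label{e:hypU}
\E\big(U^{-1}\one_{\{U<p_0\}}\big)\le\varepsilon
\end{equation}
implies $\sum_{j\ge j_0}w_j\le\delta$.
\end{prop}

Throughout, $M:=2^9$. We will choose a small universal constant $c\in(0,1)$, and then $\delta$ small in terms of $c$. The letter $C$ denotes universal constants, which may change from line to line and depend on neither $c$ nor $\delta$.

\subsection{Environments}\label{s:env}

Bernoulli percolation with parameter $p_0>1/2$ crosses large rectangles of fixed shape with probability tending to one \cite[Chapter 11]{Gri99}. Choose $L=2^{j_0}$ so that it crosses a rectangle of $(2L+1)\times L$ vertices the long way with probability at least $1-\delta^2/2$. Then choose $\varepsilon>0$ so that
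\begin{equation}\label{e:eps}
3L\varepsilon\le\delta^2/2\qquad\text{and}\qquad 2p_0^{-2L}\,L\,3^L\varepsilon\le\delta^2 .
\end{equation}
Assume \eqref{e:hypU}. In particular $\PP(U<p_0)\le\varepsilon$, and so $w_{j_0}\le\delta^2$.

Write $S_n:=\sum_{j=j_0}^nw_j$. By \eqref{e:five}, $S_{n-1}\le\delta$ implies $S_n\le6\delta$. By induction on $n$, it is therefore enough to prove that
\begin{equation}\label{e:boot}
S_n\le6\delta\quad\Longrightarrow\quad S_n\le\delta .
\end{equation}
Fix $n\ge j_0$ with $S_n\le6\delta$ for the rest of the section. For $j\ge j_0$ define
\[
\eta(j):=2^{21}\Big(\delta^2\,2^{-(j-j_0)/2}+\sum_{i=j_0}^nw_i\,2^{-|i-j|/2}\Big).
\]
Then
\begin{equation}\label{e:eta}
\sum_{j\ge j_0}\eta(j)\le C\delta,\qquad\text{and}\qquad\eta(j')\le2^{(j'-j)/2}\,\eta(j)\quad\text{for }j'\ge j .
\end{equation}

At each scale $k$ we will define a deterministic rule that cuts $u_1,u_2,\dots$ into i.i.d.\ words, called \emph{$k$-words}. We will also define a nonempty set $\cE_k$ of words, called \emph{$k$-buffers}. Let $\ell_k$ be the mean length of a $k$-word, and define $j_k$, $H_k$ and $\eta_k$ by
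\[
H_k=2^{j_k}\le\ell_k<2H_k,\qquad\eta_k:=\eta(j_k).
\]
This agrees with the earlier meaning of $j_0$, as we check below. The construction will have three properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The length of a $k$-word has second moment at most $8\ell_k^2$.
\item\label{P2} Every $k$-word ends with a $k$-buffer.
\item\label{P3} $\nu(E,mH_k)\ge e^{-m\eta_k}$ for all $E\in\cE_k$ and all integers $m\ge1$.
\end{enumerate}

Given scale $k$, define for any word $W$
\[
Z_k(W,H):=\sup_{E\in\cE_k}\frac1{\pi(EW,H)} .
\]
The supremum makes this a function of $W$ alone, so that different words have independent values. It is lower semicontinuous in the letters, hence measurable. Also $1/\pi(W,H)\le Z_k(W,H)$.

If $V$ ends with a $k$-buffer, then Lemma~\ref{l:basic}(ii) and \ref{P3} give
\begin{equation}\label{e:glue}
Z_k(VW,mH_k)\le e^{m\eta_k}\,Z_k(V,mH_k)\,Z_k(W,mH_k).
\end{equation}
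Lemma~\ref{l:basic}(iv) gives
\begin{equation}\label{e:boost}
2\big(Z_k(W,2H)-1\big)\le\psi\big(Z_k(W,H)-1\big)\le Z_k(W,H)-1 .
\end{equation}

Call $m\in\{1,2,4,\dots\}$ \emph{admissible at scale $k$} if $m\eta_k\le1$. By \eqref{e:eta}, $m=1$ is admissible. The \emph{cost} $x_k(W)\ge0$ of a $k$-word is defined by
\begin{equation}\label{e:cost}
1+x_k(W):=\min_{m\text{ admissible}}\ m\,Z_k(W,mH_k)\,e^{4\eta_k(m-1)} .
\end{equation}
The minimum allows two nearby obstacles to be crossed at different heights of a tall rectangle. The exponential factor sets aside the price of attaching this tall rectangle to its neighbors at later scales.

Let $m(W)$ be the smallest minimizer in \eqref{e:cost}. Then $m(W)\le1+x_k(W)$. Iterating \eqref{e:boost}, we get
\begin{equation}\label{e:tall}
Z_k(W,mH_k)\le1+\frac{x_k(W)}m\qquad\text{for every power of two }m\ge m(W).
\end{equation}
Call $W$ \emph{light} if $x_k(W)<1$, and \emph{heavy} otherwise. A light word has $m(W)=1$ and $Z_k(W,H_k)=1+x_k(W)$. Finally, put $\bar x_k:=\min\{x_k,1\}$ and, for a random $k$-word $W$,
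\[
X_k:=\E\,x_k(W),\qquad a_k:=\E\,\bar x_k(W),\qquad Y_k:=\frac{H_k}{\ell_k}X_k .
\]
Note that $a_k\le X_k$ and $Y_k\le X_k\le2Y_k$.

\medskip
\emph{Scale zero.} Cut $u_1,u_2,\dots$ into blocks of $L$ letters. A $0$-buffer is a block all of whose letters are at least $p_0$. A $0$-word is a run of blocks up to and including the first buffer.

\begin{lemma}\label{l:zero}
We have $H_0=L$, properties \ref{P1}--\ref{P3} hold at scale $0$, and $X_0\le3\delta^2$.
\end{lemma}

\begin{proof}
A block is a buffer with probability at least $1-L\varepsilon\ge3/4$. Hence $L\le\ell_0\le4L/3$, and \ref{P1} follows from Lemma~\ref{l:stop} with groups of one block. Property \ref{P2} is clear.

For buffers $E$ and $E'$, the choice of $L$ and \eqref{e:eps} show that $\nu(E,2L)$ and $\pi(EE',L)$ are at least $1-\delta^2$. By Lemma~\ref{l:basic}, $\nu(E,mL)\ge(1-\delta^2)^{2m}\ge e^{-m\eta_0}$. This is \ref{P3}.

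A $0$-word made of one block has cost at most $(1-\delta^2)^{-1}-1\le2\delta^2$. For a longer word we cross along a single row, which gives $Z_0(W,L)\le p_0^{-L}\prod_{i\le|W|}u_i^{-1}$. Since $\E(U^{-1})\le2+\varepsilon\le3$,
\[
\zeta:=\E\Big(\prod_{i\le L}u_i^{-1}\,;\ (u_1,\dots,u_L)\notin\cE_0\Big)\le L\,3^L\varepsilon\le\tfrac12 .
\]
The longer words thus contribute at most $p_0^{-2L}\sum_{r\ge1}\zeta^r\le\delta^2$ to $X_0$, by \eqref{e:eps}.
\end{proof}

\emph{From scale $k$ to scale $k+1$.} Suppose that scale $k$ has been constructed, with $j_k\le n$ and $X_k\le2\delta$. Arrange the $k$-words in consecutive groups of $M$. A group $G=W_1\cdots W_M$ is a $(k+1)$-buffer if
\begin{equation}\label{e:buffer}
\sum_{i\le M}\bar x_k(W_i)\le16Ma_k\qquad\text{and}\qquad\nu(G,mH_k)\ge e^{-64mw_{j_k}}\ \text{ for all }m\ge1 .
\end{equation}
A $(k+1)$-word is a run of groups up to and including the first buffer. Since $16Ma_k<1$ for small $\delta$, all the $k$-words in a $(k+1)$-buffer are light.

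\begin{lemma}\label{l:step}
A group is a $(k+1)$-buffer with probability at least $3/4$. Properties \ref{P1}--\ref{P3} hold at scale $k+1$, and $D:=H_{k+1}/H_k\in\{M,2M\}$.
\end{lemma}

\begin{proof}
Consider the first group $G$. By Markov's inequality, the first condition in \eqref{e:buffer} fails with probability at most $1/16$. By \ref{P1} and Chebyshev's inequality,
\begin{equation}\label{e:long}
\PP\big(|G|<M\ell_k/2\big)\le32/M=1/16 .
\end{equation}
Let $V:=(u_1,\dots,u_{H_k-1})$, which is a subword of $G$ when $|G|\ge M\ell_k/2$. The symmetry between rows and columns gives $\E[1-\nu(V,2H_k)]=w_{j_k}$. Also $\E[1-\pi(V,H_k)]\le w_{j_k}$. So, outside an event of probability at most $1/16$,
\[
\nu(V,2H_k)\,\pi(V,H_k)\ge1-32w_{j_k}\ge e^{-64w_{j_k}} .
\]
By Lemma~\ref{l:basic}(i) and (iii), the second condition in \eqref{e:buffer} fails with probability at most $2/16$. This proves the first claim.

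Let $N$ be the number of $k$-words in a $(k+1)$-word. Then $M\le\E N\le4M/3$, and Wald's identity gives
\begin{equation}\label{e:wald}
\ell_{k+1}=\ell_k\,\E N .
\end{equation}
Hence $D\in\{M,2M\}$. By Lemma~\ref{l:stop}, the length of a $(k+1)$-word has second moment at most $4(M^2+8M)\ell_k^2\le8\ell_{k+1}^2$, which is \ref{P1}. Property \ref{P2} is clear. Since $j_k\le n$ and $D\le2^{10}$, the definition of $\eta$ gives $\eta_{k+1}\ge2^{16}w_{j_k}\ge64Dw_{j_k}$. So \ref{P3} follows from \eqref{e:buffer}.
\end{proof}

\subsection{Crossing events}\label{s:cross}

Proposition~\ref{p:main} follows from two estimates. In both, we assume that scale $k$ has been constructed with $j_k\le n$ and $X_k\le2\delta$.

\begin{lemma}\label{l:rec}
$Y_{k+1}\le Y_k-a_k/12+C\delta\eta_k$.
\end{lemma}

\begin{lemma}\label{l:w}
$w_j\le C(a_k+\eta_k^2)$ for all $j$ with $j_k<j\le j_{k+1}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:main}]
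We have $Y_0\le3\delta^2$ by Lemma~\ref{l:zero}. As long as the construction runs, Lemma~\ref{l:rec} and \eqref{e:eta} give
\[
Y_{k+1}+\frac1{12}\sum_{i\le k}a_i\le3\delta^2+C\delta\sum_{i\le k}\eta_i\le C\delta^2 .
\]
For small $\delta$ this implies $X_{k+1}\le2\delta$. The construction therefore continues until $j_k$ exceeds $n$, and the sum of $a_k$ over all $k$ with $j_k\le n$ is at most $C\delta^2$. Since $j_{k+1}-j_k\le10$, Lemma~\ref{l:w} yields
\[
S_n\le\delta^2+C\sum_{k;\ j_k\le n}(a_k+\eta_k^2)\le C\delta^2\le\delta .
\]
This is \eqref{e:boot}.
\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{l:rec}]
Write $a,\eta,X$ for $a_k,\eta_k,X_k$, and let $b:=a+\eta\le C\delta$. By \eqref{e:eta},
\begin{equation}\label{e:etaD}
\eta_{k+1}\le\sqrt D\,\eta .
\end{equation}
In particular, if $m\ge D$ is admissible at scale $k$, then $m/D$ is admissible at scale $k+1$.

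Let $W'=W_1\cdots W_N$ be a $(k+1)$-word, made of $T=N/M$ groups. Write $x_i:=x_k(W_i)$ and $x':=x_{k+1}(W')$, and let $*$ be an index at which $x_i$ is largest. Put
\[
s:=16Ma+(M+N+2)\eta .
\]
For small $\delta$ we have $s\le16MTb\le T/10$.

We start with a bound on crossings of $W'$. Let $I\subseteq\{1,\dots,N\}$ contain the indices of all the heavy words. We claim that, for every integer $m\ge1$,
\begin{equation}\label{e:star}
Z_{k+1}(W',mH_k)\le e^{s-2\eta}\prod_{i\notin I}(1+x_i)\prod_{i\in I}\big(e^{2m\eta}Z_k(W_i,mH_k)\big).
\end{equation}
To see this, fix $G\in\cE_{k+1}$ and recall that $1/\pi(GW',mH_k)\le Z_k(GW',mH_k)$. Cut $GW'$ into the words $W_i$ with $i\in I$ and the maximal runs of the other $k$-words, all of which are light. There are at most $2|I|$ cuts, and by \eqref{e:glue} each one costs a factor $e^{m\eta}$. For each run, bound $Z_k(\cdot,mH_k)$ by $Z_k(\cdot,H_k)$ and apply \eqref{e:glue} at height $H_k$. This costs at most $e^{(M+N)\eta}$ in total, and each light word contributes one plus its cost. By \eqref{e:buffer}, the words of $G$ contribute at most $e^{16Ma}$. The claim follows.

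\medskip
\emph{Case 1: at most one of the $W_i$ is heavy.} Let $m:=m(W_*)$, and define
\[
\Pi:=\prod_{i\ne*}(1+x_i),\qquad 1+z:=e^s\,\Pi\,(1+x_*).
\]
By \eqref{e:star} with $I=\{*\}$ and by \eqref{e:cost},
\begin{equation}\label{e:one}
m\,Z_{k+1}(W',mH_k)\le(1+z)\,e^{-2\eta(m-1)} .
\end{equation}
We show that
\begin{equation}\label{e:Dx}
Dx'\le\psi(z).
\end{equation}
There are three possibilities.
\begin{itemize}
\item If $m=1$, use $x'\le Z_{k+1}(W',DH_k)-1$. Iterating \eqref{e:boost} at scale $k+1$ gives $Dx'\le\psi(Z_{k+1}(W',H_k)-1)\le\psi(z)$.
\item If $2\le m\le D$, the same argument gives $Dx'\le m(Z_{k+1}(W',mH_k)-1)\le z-1$.
\item If $m>D$, use $m/D$ in the definition of $x'$. By \eqref{e:etaD} we have $4\eta_{k+1}(m/D-1)\le2\eta(m-1)$. So \eqref{e:one} gives $D(1+x')\le1+z$, and again $Dx'\le z-1$.
\end{itemize}
Since $z-1\le\psi(z)$, this proves \eqref{e:Dx}.

Next we compare $\psi(z)$ with $\psi(x_*)$. By convexity and \eqref{e:psi},
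\[
\psi(z)-\psi(x_*)\le(e^s\Pi-1)\,(1+x_*)\min\{1,4z\}.
\]
We have $e^s\Pi-1\le e^s(\Pi-1+s)$. We also have
\[
(1+x_*)\min\{1,4z\}\le16(s+Nx_*).
\]
This is clear if $s+Nx_*\ge1$. Otherwise $x_*<1$ and $z\le e^{s+Nx_*}-1\le2(s+Nx_*)$, which again gives the bound. Using $s\le16MTb\le T/10$ and $T^2e^{T/10}\le C2^T$, we obtain
\[
Dx'\le\psi(x_*)+C\,2^T(x_*+b)(\Pi-1+b).
\]
All the words other than $W_*$ are light, so $\Pi=\prod_{i\ne*}(1+\bar x_k(W_i))$. Bound the right-hand side by its sum over all possible values of $*$. Apply Wald's identity and \eqref{e:psi} to the first term. Apply Lemma~\ref{l:stop}, with $f=x_k+b$ and $g=\bar x_k$, to the second. This gives
\begin{equation}\label{e:case1}
\E(Dx';\ \text{Case 1})\le\E N\,\Big(X-\frac a3\Big)+C(X+b)(a+b)\le\E N\,\Big(X-\frac a3\Big)+C\delta b .
\end{equation}

\medskip
\emph{Case 2: at least two of the $W_i$ are heavy.} Let $I$ be the set of their indices. Let $m_0$ be the largest power of two not exceeding $c/b$. If $\delta$ is small in terms of $c$, then $m_0\ge D$. Put
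\[
m:=\max\big\{m_0,\ \max_{i\in I}m(W_i)\big\}.
\]
This number is admissible at scale $k$, and $m\le m_0+2x_*$. Use $m/D$ in the definition of $x'$. By \eqref{e:etaD}, the exponential factor in \eqref{e:cost} is at most $e^{4/\sqrt D}\le e$. So \eqref{e:star} and \eqref{e:tall} give
\begin{align*}
Dx'&\le e^{1+s}\,m\prod_{i\notin I}(1+x_i)\prod_{i\in I}e^2\Big(1+\frac{x_i}m\Big)\\
&\le e^{3+s}(m_0+3x_*)\prod_{i\notin I}(1+x_i)\prod_{i\in I\setminus\{*\}}e^2\Big(1+\frac{x_i}{m_0}\Big).
\end{align*}
Define
\[
f:=(m_0+3x_k)\one_{\{x_k\ge1\}},\qquad g:=x_k\one_{\{x_k<1\}}+e^2\Big(1+\frac{x_k}{m_0}\Big)\one_{\{x_k\ge1\}} .
\]
Since $I\setminus\{*\}$ is not empty,
\[
Dx'\le C\,2^Tf(W_*)\Big(\prod_{i\ne*}\big(1+g(W_i)\big)-1\Big).
\]
A $k$-word is heavy with probability at most $a$, and $c/(2b)\le m_0\le c/b$. Hence, for $\delta\le c/6$,
\[
\E f\le m_0a+3X\le2c,\qquad\E g\le C\Big(a+\frac{\delta b}c\Big).
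\]
In particular $B\,\E g\le1/2$ for small $\delta$, and \eqref{e:tag2} gives
\begin{equation}\label{e:case2}
\E(Dx';\ \text{Case 2})\le C(ca+\delta b).
\end{equation}

Add \eqref{e:case1} and \eqref{e:case2}, and multiply by $H_k/\ell_{k+1}\le1$. Using \eqref{e:wald} and $H_k/\ell_k>1/2$, we get
\[
Y_{k+1}\le Y_k-\frac a6+C(ca+\delta a+\delta\eta).
\]
Choosing first $c$ and then $\delta$ small enough completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:w}]
For $j_k<j\le j_{k+1}$ we have $w_j\le A(4MH_k,2H_k)$. Let $W_1,W_2,\dots$ be the successive $k$-words, and let $Q$ be the least integer with $|W_1\cdots W_Q|\ge4MH_k$.

Every $k$-word satisfies $1-1/Z_k(W,H_k)\le\bar x_k(W)$. Together with \eqref{e:glue}, this gives
\[
1-\pi(W_1\cdots W_Q,H_k)\le\min\Big\{1,\ \sum_{i\le Q}\bar x_k(W_i)+Q\eta_k\Big\}.
\]
Squaring and using Lemma~\ref{l:basic}(iv), we get
\[
A(4MH_k,2H_k)\le2\,\E\sum_{i\le Q}\bar x_k(W_i)+2\eta_k^2\,\E(Q^2)=2a_k\,\E Q+2\eta_k^2\,\E(Q^2).
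\]
The equality is Wald's identity. Now $Q/M$ is at most the number of groups needed to see eight groups of length at least $MH_k/2$. By \eqref{e:long}, $\E(Q^2)\le C$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:perc}}

Take $\varepsilon(p_0)$, $j_0$ and $L=2^{j_0}$ as in Section~\ref{s:multi}. For $j\ge j_0$ with $j-j_0$ even, consider a horizontal crossing of $[0,2^{j+1})\times[0,2^j)$. For $j-j_0$ odd, consider a vertical crossing of $[0,2^j)\times[0,2^{j+1})$. By Proposition~\ref{p:main}, all these crossings exist with probability at least $1/2$. Consecutive crossings meet, so they form an infinite cluster.

This cluster contains $o$ if all the edges in $[0,2L)\times[0,L)$ are open. By \eqref{e:eps}, that event has probability at least $p_0^{4L^2}/2$. The FKG inequality gives
\[
\PP(o\leftrightarrow\infty)\ge p_0^{4L^2}/4=:\theta_0(p_0).
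\]
For the last claim of the theorem, note that $U^{-1}\one_{\{U<3/4\}}\le4(U^{-1}-1)$, and take $\varepsilon_*:=\varepsilon(3/4)/4$. \qed

\medskip
We record a by-product. Four rectangles with sides $2^{j+2}$ and $2^j$ form a square annulus around the origin. By \eqref{e:five}, they are all crossed the long way with probability at least $1-20w_j$. By the Borel--Cantelli lemma, under the hypothesis of Theorem~\ref{t:perc}, almost surely
\begin{equation}\label{e:circuits}
\text{there is an infinite cluster, and every finite set is surrounded by an open circuit.}
\end{equation}

\subsection{Proof of Theorem~\ref{t:noperc}}

\begin{proof}[Proof of (a)]
The idea is that the dual configuration contains a stretched lattice to which Theorem~\ref{t:perc} applies. Let $K:=1+1/\varepsilon_*$, and suppose that $r:=\PP(U\le t)\ge Kt$. Consider the dual vertical lines with abscissa $i-1/2$ for those $i$ with $u_i\le t$. Consider also the dual horizontal lines with ordinate $j-1/2$ for those $j$ with $v_j\le t$.

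Given the environment, each dual edge on these lines is dual-open with probability at least $1-t$, independently. The lines form a grid whose gaps are independent and geometric with parameter $r$, except that the two gaps containing the origin are size-biased. If $\xi'$ has this geometric law, then
\[
\E\big((1-t)^{-\xi'}\big)=\frac r{r-t}\le\frac K{K-1}=1+\varepsilon_* .
\]
So \eqref{e:circuits} holds for the stretched lattice with gap law $\xi'$ and parameter $1-t$. Size-biasing two gaps is an absolutely continuous change of measure. Hence \eqref{e:circuits} also holds almost surely for the dual configuration. In particular, all open clusters are finite.
\end{proof}

\begin{proof}[Proof of (b)]
Here $U\le\bar p$ for some $\bar p<1$, and $\E(U^{-1})=\infty$. Let $R:=(1+\bar p)/(1-\bar p)$ and $t_0:=1/(4R)$. Choose $t_1>0$ such that $\E(U^{-1};\,t_1\le U\le t_0)\ge8R$. Then, for every $m\ge1$,
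\[
\E\big((u_1\cdots u_m)^{-1};\ t_1\le u_i\le t_0\text{ for all }i\le m\big)\ge(8R)^m .
\]
On this event the product lies in one of $O(m)$ intervals $(y/2,y]$, with $y$ a power of two. So for all large $m$ there is $y=y(m)$ such that, with $z:=(2R)^my$,
\begin{equation}\label{e:wall}
\PP\big(u_i\le t_0\text{ for all }i\le m,\ \ u_1\cdots u_m\le y\big)\ge3^mz .
\end{equation}
Call $m$ consecutive columns a \emph{wall} if they satisfy the event in \eqref{e:wall}. Define walls of rows in the same way.

We bound the probability, given the environment, that a given vertex on one side of a wall is joined to the other side within the wall. A self-avoiding path that does this has $h\ge m$ horizontal edges, at least one in each column. These edges are all open with probability at most $yt_0^{h-m}$. Each of them has two possible directions and is preceded by a straight vertical run, possibly empty. Summing over that run gives a factor of at most $\sum_{l\in\Z}\bar p^{|l|}=R$. The probability is therefore at most
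\[
\sum_{h\ge m}(2R)^h\,y\,t_0^{h-m}=2z .
\]

Let $n:=\lfloor2^{-m}/z\rfloor$. By \eqref{e:wall} we have $z\le3^{-m}$, so $n\ge\lfloor(3/2)^m\rfloor$. Moreover $\lfloor n/m\rfloor3^mz\to\infty$ as $m\to\infty$. Hence, with probability tending to one, each of the index ranges $(n,2n]$ and $(-2n,-n]$ contains a wall of columns and a wall of rows. A path from $o$ to $\partial B_{2n}$ inside $B_{2n}$ must cross one of these four walls. Given their presence, this has probability at most $8z(4n+1)$, which tends to zero. Hence $\PP(o\leftrightarrow\infty)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:jump} and of its consequences}

Suppose that condition (a) of Theorem~\ref{t:noperc} fails, so that $\PP(U\le t)<Kt$ for all $t\in(0,1)$. Then, for $\sigma\in(0,1)$,
\begin{equation}\label{e:frac}
\E(U^{-\sigma})\le1+\int_1^\infty\min\{1,Ky^{-1/\sigma}\}\,dy=\frac{K^\sigma}{1-\sigma}.
\end{equation}

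\begin{proof}[Proof of Theorem~\ref{t:jump}]
Theorem~\ref{t:perc} gives $\theta(p_*)>0$. If $p<p_*$, then $p^\sigma<p_*$ for some $\sigma<1$. So $U=p^\xi$ satisfies $\E(U^{-\sigma})=\infty$. By \eqref{e:frac}, condition (a) of Theorem~\ref{t:noperc} holds. Hence $\theta(p)=0$ and there is an infinite dual cluster.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ising}]
Let $\tilde p:=p/(p+q(1-p))$. For $q\ge1$, the free and the wired random-cluster measures both dominate Bernoulli percolation with parameter $\tilde p$ \cite[Chapter 3]{Gri06}. So they have an infinite cluster when $\tilde p\ge p_*$.

For the converse, consider a side of length $l$ and condition on all the edges outside it. If its endpoints are not connected outside it, the side is fully open with probability $\tilde p^{\,l}$. If they are connected, the probability is
\[
\frac{\tilde p^{\,l}}{\tilde p^{\,l}+(1-\tilde p^{\,l})/q}\le q\,\tilde p^{\,l}.
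\]
The set of fully open sides is therefore dominated by the model \eqref{e:model} with $U=\min\{1,q\tilde p^{\,\xi}\}$. This holds in finite volume with either boundary condition, and hence in the limit. If $\tilde p<p_*$, then $\E(U^{-\sigma})=\infty$ for some $\sigma<1$. By \eqref{e:frac} and Theorem~\ref{t:noperc}, there is no infinite cluster.

For the Ising model, $q=2$ and $p=1-e^{-2\beta}$, so that $\tilde p=\tanh\beta$. The spontaneous magnetization at $o$ equals the wired probability of $\{o\leftrightarrow\infty\}$ \cite{Gri06}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:orlicz}]
Fix a universal $\sigma\in(0,1)$ with $2^\sigma\le1+\varepsilon_*$ and $K^\sigma/(1-\sigma)\le2$. If $\|\xi\|<\infty$ and $p=e^{-\sigma/\|\xi\|}$, Jensen's inequality gives $\E(p^{-\xi})\le2^\sigma$. So $\theta(p)>0$ by Theorem~\ref{t:perc}.

Conversely, if $p<1$ and $\theta(p)>0$, then Theorem~\ref{t:noperc} and \eqref{e:frac} give $\E(p^{-\sigma\xi})\le2$. That is, $\sigma\log(1/p)\le1/\|\xi\|$. We may take $C_0=1/\sigma$.
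\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lengths}]
Let $U_*:=p_*^\xi$.

(a) Look for a column and a row with parameter at most $1/n$ in each of the index ranges $(n,2n]$ and $(-2n,-n]$. All four exist with probability at least $\big(\tfrac12\min\{1,n\PP(U_*\le1/n)\}\big)^4$. They determine a dual rectangle around $B_n$ with at most $16n$ edges. It is dual-open with conditional probability at least $(1-1/n)^{16n}\ge4^{-16}$. These events are independent of $\{o\leftrightarrow\partial B_n\}$, which has probability at least $\theta(p_c)$.

(b) Write $p=p_*^{1+h}$, so that $h$ is of order $p_c-p$. Let $n$ be the largest integer with $n^{2h}\le1+\varepsilon_*/4$. Define $\widetilde U:=U_*^{1+h}$ if $U_*\ge n^{-2}$, and $\widetilde U:=1$ otherwise. Then
\[
\E(\widetilde U^{-1})\le n^{2h}\,\E(U_*^{-1})\le1+\varepsilon_* .
\]
So Theorem~\ref{t:perc} applies to the model \eqref{e:model} built from $\widetilde U$. Since $\PP(U_*<n^{-2})\le2n^{-2}$, that model agrees on $B_n$ with the model at parameter $p$, outside an event of probability at most $8/n$. Hence $\PP_p(o\leftrightarrow\partial B_n)\ge\theta_0(3/4)-8/n$. As $\log n$ is of order $1/h$, the claim follows.
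\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} M.~Aizenman and C.~M. Newman, \emph{Discontinuity of the percolation density in one-dimensional $1/|x-y|^2$ percolation models}, Comm. Math. Phys. \textbf{107} (1986).

\bibitem{AH} O.~Angel and T.~Hutchcroft, \emph{Counterexamples for percolation on unimodular random graphs}, arXiv:1710.03003.

\bibitem{BS} R.~Basu and A.~Sly, \emph{Lipschitz embeddings of random sequences}, Probab. Theory Related Fields \textbf{159} (2014).

\bibitem{BSSS} E.~Borel, M.~S\'a, R.~Sanchis and R.~W.~C. Silva, \emph{Near-critical percolation with sparse reinforcements}, arXiv:2608.17073.

\bibitem{BDS} M.~Bramson, R.~Durrett and R.~H. Schonmann, \emph{The contact process in a random environment}, Ann. Probab. \textbf{19} (1991).

\bibitem{CC} J.~T. Chayes and L.~Chayes, \emph{Critical points and intermediate phases on wedges of $\Z^d$}, J. Phys. A \textbf{19} (1986).

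\bibitem{Fisher} D.~S. Fisher, \emph{Critical behavior of random transverse-field Ising spin chains}, Phys. Rev. B \textbf{51} (1995).

\bibitem{Gacs} P.~G\'acs, \emph{Compatible sequences and a slow Winkler percolation}, Combin. Probab. Comput. \textbf{13} (2004).

\bibitem{Gri99} G.~Grimmett, \emph{Percolation}, second edition, Springer, 1999.

\bibitem{Gri06} G.~Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{GLSS} I.~Guedes, P.~C. Lima, M.~S\'a and R.~Sanchis, \emph{Phase transition on randomly horizontally stretched square lattice}, arXiv:2508.11763.

\bibitem{HSST1} M.~R. Hil\'ario, M.~S\'a, R.~Sanchis and A.~Teixeira, \emph{Phase transition for percolation on a randomly stretched square lattice}, Ann. Appl. Probab. \textbf{33} (2023), 3145--3168; arXiv:1912.03320.

\bibitem{HSST2} M.~R. Hil\'ario, M.~S\'a, R.~Sanchis and A.~Teixeira, \emph{A new proof for percolation phase transition on stretched lattices}, arXiv:2311.14644.

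\bibitem{Hof} C.~Hoffman, \emph{Phase transition in dependent percolation}, Comm. Math. Phys. \textbf{254} (2005).

\bibitem{JMP} J.~Jonasson, E.~Mossel and Y.~Peres, \emph{Percolation in a dependent random environment}, Random Structures Algorithms \textbf{16} (2000).

\bibitem{MW} B.~M. McCoy and T.~T. Wu, \emph{Theory of a two-dimensional Ising model with random impurities. I. Thermodynamics}, Phys. Rev. \textbf{176} (1968).

\bibitem{OAI} OpenAI, \emph{No percolation at criticality on quasi-transitive graphs}, preprint (2026), github.com/openai/math.

\bibitem{PYP} T.~Pfeffer, Z.~Yao and L.~Pollet, \emph{Strong randomness criticality in the scratched-XY model}, arXiv:1807.09184.

\end{thebibliography}

\end{document}
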